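\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\operatorname{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}

\title{A quadratic-time annealing method for estimating random-cluster partition functions on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every real cluster weight $q\in[1,2]$, the random-cluster partition function of any ferromagnetic weighted graph with $n$ vertices and $m$ edges can be estimated to relative error $\eps$ from a single run of $O(n/\eps^2)$ sweeps of the Chayes--Machta cluster dynamics. The bound has an explicit absolute constant and no logarithmic factors, and it holds at every temperature. For fixed $q>1$, it matches the number of draws that an annealing estimator would need from an exact sampler. The running time is $O\{(m+n)n/\eps^2\}$, or $\widetilde O(m+n^2/\eps^2)$ after a contraction step. This places the whole region $x,y>1$, $1\le(x-1)(y-1)\le2$ of the Tutte plane within near-quadratic time, whereas the problem is \#BIS-hard for every $q>2$. The estimator is annealed importance sampling in the external field, with a schedule that does not depend on the edges. Our analysis makes no use of mixing times. It rests on a third-moment identity along an exploration of one cluster, which has a favorable sign when $q\le2$.
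\end{abstract}

\section{Introduction}\label{sec:intro}

Estimating the normalizing constant, or partition function, of a model defined on a graph is a recurring task in statistics, physics, and computer science. For example, statisticians need this constant to infer the interaction strength of a hidden Markov random field \citep{green2002}, and physicists obtain free energies from its logarithm. Many such problems are instances of the random-cluster model \citep{fk1972,grimmett2006}. Given a graph $G=(V,E)$ with $n$ vertices and $m$ edges, weights $J_e>0$, and a cluster weight $q>0$, its partition function is
\begin{equation}\label{eq:Z}
Z=\sum_{\omega\subseteq E}q^{k(\omega)}\prod_{e\in\omega}\left(e^{J_e}-1\right),
\end{equation}
where $k(\omega)$ counts the connected components, or clusters, of $(V,\omega)$. Normalizing the summands gives the random-cluster distribution. The case $q=2$ is the ferromagnetic Ising model. When $q=(x-1)(y-1)$ and $e^{J_e}=y$ for all $e$, the sum equals the Tutte polynomial of $G$ at $(x,y)$ up to an explicit factor.

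What is known about approximating $Z$ on general graphs depends on which of four ranges contains $q$. For $q\le1$, log-concavity yields a fully polynomial randomized approximation scheme (FPRAS) \citep{alov2019}. For $q>2$, approximation is at least as hard as \#BIS, the problem of counting independent sets in bipartite graphs \citep{gj2012}. For $q=2$, an FPRAS was found by \citet{js1993}. Later work established polynomial mixing of the Swendsen--Wang algorithm \citep{guojerrum2018} and near-linear-time sampling in a nonzero field \citep{chenzhang2023}. Recently, \citet{fgz2026} gave a zero-field sampler that runs in time $\widetilde O(m+n^2)$ at fixed temperature, where $\widetilde O$ hides logarithmic factors. Even if that cost is granted at all temperatures, the standard reduction from counting to sampling takes time $\widetilde O(m+n^3/\eps^2)$. The remaining range $1<q<2$ was left open by \citet{gj2012}, and we know of no published algorithm that covers it on general graphs.

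The natural goal for a Monte Carlo method is quadratic time. Annealing reductions use about $n/\eps^2$ samples \citep{svv2009,kolmogorov2018,glyyz2026}, and a sample takes at least linear time to write down. Two difficulties stand in the way. The first is {\it critical slowing down}: near a phase transition, one sample may require polynomially many sweeps through the graph \citep{lisokal1989,lnnp2014}, and \citet{fgz2026} conjecture that the single-edge dynamics does not mix in near-linear time. The second is the {\it lack of an even-subgraph representation}. The Ising results above rely on this representation, which is not available for non-integer $q$.

We reach the quadratic goal for all $q\in[1,2]$. Our estimator (1) applies to every graph and all positive weights, (2) uses $O(n/\eps^2)$ sweeps in total, (3) requires no tuning, and (4) is assembled from two standard components, annealed importance sampling \citep{jarzynski1997,neal2001} and the cluster dynamics of \citet{cm1998}. Like \citet{js1993}, we anneal in the external field. Critical slowing down turns out to cost only a constant factor along this path.

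The analysis has three parts. We first bound the error of the estimator by an integral along the path, called its action. Such integrals describe dissipation in slowly driven systems \citep{sivak2012}. They were turned into non-asymptotic guarantees for Langevin diffusions by \citet{gtc2025} and, for sampling with discrete chains on a Poisson clock, by \citet{he2026}. We give a short proof of the version that we need. Second, we control the integrand by the second and third moments of the magnetization. This is the main new step. Third, we observe that these moments are derivatives of one bounded function of the field, so that the action is $O(n)$ wherever the phase transitions may lie.

Section~\ref{sec:method} describes the estimator and states the main theorems. Section~\ref{sec:analysis} presents the three parts of the analysis and a matching lower bound. Section~\ref{sec:discussion} discusses the scope of the results. The remaining proofs are in the appendices.

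\section{Annealed cluster dynamics}\label{sec:method}

Throughout, $1<q\le2$. The case $q=1$ is immediate, because then $Z=e^{J(E)}$, where $J(S)=\sum_{e\in S}J_e$. We may take $G$ to be simple: a loop multiplies $Z$ by $e^{J_e}$, and parallel edges can be merged by adding their weights. In running times, arithmetic operations, elementary functions, and uniform random numbers have unit cost.

\subsection{The path of distributions}\label{sec:path}

Following \citet{cm1998}, we split the weight $q$ of each cluster into an {\it active} part $1$ and an {\it inactive} part $q-1$. A state is a pair $x=(B,\eta)$. Here $B\subseteq V$ is the set of inactive vertices and $\eta$ is a subset of $E(B)$, the edges with both endpoints in $B$. For $z\in[0,1]$, define
\[
w_z(x)=z^{|B|}\,(q-1)^{k_B(\eta)}\,e^{J(E(V\setminus B))}\prod_{e\in\eta}\left(e^{J_e}-1\right),
\]
where $k_B(\eta)$ counts the clusters of $(B,\eta)$ and $0^0=1$. Let $Z(z)=\sum_xw_z(x)$ and $\mu_z=w_z/Z(z)$. Expanding $e^{J(E(V\setminus B))}$ as a sum over subsets of $E(V\setminus B)$ gives
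\begin{equation}\label{eq:Zz}
Z(z)=\sum_{\omega\subseteq E}\ \prod_{e\in\omega}\left(e^{J_e}-1\right)\prod_{C}\left\{1+(q-1)z^{|C|}\right\},
\end{equation}
where $C$ ranges over the clusters of $\omega$. Thus $Z(0)=e^{J(E)}$ is known, $Z(1)=Z$ is the target, and $\mu_0$ is the point mass at $(\varnothing,\varnothing)$. We call $h=-\log z$ the field.

\subsection{A data augmentation sweep}\label{sec:sweep}

Let $p_e=1-e^{-J_e}$. One sweep $P_z$ updates the state $(B,\eta)$ in three steps.
\begin{enumerate}
\item Form $\omega$ by adding to $\eta$ each edge $e\in E(V\setminus B)$ independently with probability $p_e$.
\item Mark each vertex of $V\setminus B$ independently with probability $1-z$.
\item Declare active every cluster of $\omega$ that contains a mark. Declare each other cluster active independently with probability $1/q$. The new state is $(B',\omega\cap E(B'))$, where $B'$ is the union of the inactive clusters.
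\end{enumerate}
A sweep takes $O(m+n)$ time. It is a two-block Gibbs sampler whose auxiliary variable consists of $\omega$ and the marks, so it is reversible with respect to $\mu_z$ for $z>0$. We verify this in Appendix~\ref{app:rooted}.

\subsection{The estimator}\label{sec:estimator}

Fix $T>0$. Let $s_1<\dots<s_N$ be the points of a Poisson process of rate $T$ on $(0,1)$, and put $s_0=0$ and $s_{N+1}=1$. The schedule is
\begin{equation}\label{eq:schedule}
z_i=z(s_i),\qquad z(s)=\sin^2(\pi s/2).
\end{equation}
Start from $X_0=(\varnothing,\varnothing)$. For $i=1,\dots,N$, obtain $X_i=(B_i,\eta_i)$ from $X_{i-1}$ by a single sweep $P_{z_i}$. The estimator is
\begin{equation}\label{eq:estimator}
\hat Z=e^{J(E)}\prod_{i=1}^N\left(\frac{z_{i+1}}{z_i}\right)^{|B_i|}.
\end{equation}

\begin{theorem}\label{thm:main}
For every graph, all positive weights, every $q\in(1,2]$, and every $T>0$,
\begin{equation}\label{eq:main}
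\E\left\{\Big(\sqrt{\hat Z/Z}-1\Big)^2\right\}\le\frac{9n}{T}.
\end{equation}
In particular, for $\eps\in(0,1)$, the choice $T=220n/\eps^2$ gives $\Pr(|\hat Z/Z-1|\le\eps)\ge3/4$ in expected time $O\{(m+n)n/\eps^2\}$. Moreover, the law of $X_N$ is within total variation distance $3\sqrt{n/T}$ of $\mu_1$.
\end{theorem}

\noindent Taking the median of independent runs reduces the failure probability geometrically. Applying step~1 to $X_N$ gives an approximate sample from the random-cluster distribution. Ising models with nonnegative vertex fields are covered as well, since such fields can be written as edges to one extra vertex.

Finite precision causes no difficulty. Except with probability $\delta+e^{-T/3}$, we have $N\le2T$ and $s_1\ge\delta/T$, hence $z_1\ge(\delta/T)^2$. It then suffices to keep $O\{\log(nT/\delta)\}$ bits of each $z_i$ and of each coin bias. Stopping the run after $2T$ sweeps therefore gives an FPRAS in the usual sense when $q$ and the $e^{J_e}$ are rational.

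\subsection{An efficient implementation for dense graphs}\label{sec:dense}

\citet{fgz2026} observed that highly connected parts of a graph can be contracted with little effect on the Ising model. They find these parts with the edge strengths of \citet{bk2015}. We use a sampling test, which handles arbitrary weights directly.

By {\it percolation at intensity $t$} we mean that each edge $e$ is opened independently with probability $1-e^{-tJ_e}$. Assume $m\ge1$, let $L=\lceil\log_4(100m/\eps)\rceil$, and draw $L$ independent percolations at intensity $1/(2L)$. Let $S$ be the set of edges whose endpoints are connected in all $L$ of them. We run the estimator on the contracted graph $G/S$ with $T=1000n/\eps^2$ and multiply the result by $e^{J(S)}$.

\begin{theorem}\label{thm:dense}
For every graph, all positive weights, every $q\in(1,2]$, and every $\eps\in(0,1)$, this procedure estimates $Z$ to relative error $\eps$ with probability at least $3/4$. It can be implemented in expected time
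\[
O\left\{m\log(n/\eps)+n^2\eps^{-2}\log^2(n/\eps)\right\},
\]
with an absolute implied constant.
\end{theorem}

\noindent The proof is in Appendix~\ref{app:dense}. For dense graphs and fixed $\eps$, the running time is within logarithmic factors of the size of the input.

\section{Error analysis}\label{sec:analysis}

\subsection{An error bound without a spectral gap}

Consider any path $(\nu_s)_{0\le s\le1}$ of distributions on a finite set. Suppose that $\nu_s$ is positive for $s>0$ and that $s\mapsto\sqrt{\nu_s}$ is continuously differentiable on $[0,1]$. For $s\in(0,1]$, let $K_s$ be a Markov kernel that is reversible with respect to $\nu_s$ and continuous in $s$. Its Dirichlet form is
\[
\cE_s(f)=\sum_x\nu_s(x)f(x)\{f(x)-K_sf(x)\}.
\]
With $s_0,\dots,s_{N+1}$ as in Section~\ref{sec:estimator}, draw $X_0\sim\nu_0$ and $X_i\sim K_{s_i}(X_{i-1},\cdot)$, and set
\[
W=\prod_{i=0}^N\frac{\nu_{s_{i+1}}(X_i)}{\nu_{s_i}(X_i)}.
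\]

\begin{proposition}\label{prop:ais}
Suppose that, for all $s\in(0,1)$ and all functions $f$,
\begin{equation}\label{eq:speed}
\Big\{\sum_xf(x)\,\partial_s\nu_s(x)\Big\}^2\le\alpha(s)\,\cE_s(f),
\end{equation}
and let $\cA=\int_0^1\alpha(s)\,ds$. Then $\E\{(\sqrt W-1)^2\}\le\cA/(2T)$. The squared total variation distance between the law of $X_N$ and $\nu_1$ is also at most $\cA/(2T)$.
\end{proposition}

\noindent The proof is in Appendix~\ref{app:ais}. We call $\cA$ the action. Condition \eqref{eq:speed} concerns only the direction in which the path moves, and only the integral of $\alpha$ matters.

\subsection{A covariance bound for the number of inactive vertices}

Along our path, the left side of \eqref{eq:speed} is a multiple of $\Cov(f,|B|)^2$. Let $b(h)$ be the mean of $|B|$ under $\mu_z$ with $z=e^{-h}$. Since these distributions form an exponential family in $h$,
\begin{equation}\label{eq:cumulants}
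-b'(h)=\Var(|B|),\qquad b''(h)=\E\left[\{|B|-b(h)\}^3\right].
\end{equation}

\begin{proposition}\label{prop:cov}
Let $1<q\le2$, $h>0$, and $z=e^{-h}$, and let $\cE$ be the Dirichlet form of $P_z$. Then $b''(h)\ge0$ and, for every function $f$ of the state,
\[
\Cov_{\mu_z}(f,|B|)^2\le Q(h)\,\cE(f),\qquad Q(h)=-b'(h)+\left(\frac n4\right)^{1/3}b''(h)^{2/3}.
\]
\end{proposition}

\noindent For an exact sampler, the best constant would be the variance $-b'(h)$. The second term of $Q$ therefore bounds the entire cost of using a Markov chain. For $q=2$, the inequality $b''\ge0$ follows from \citet{ghs1970}.

The proof, in Appendix~\ref{app:cov}, reveals the marked clusters one edge at a time. After each edge it corrects a linear function of the activity indicators, so that its conditional mean stays at zero. Every correction raises the third moment of this function by an amount cubic in the size of the correction. At the end, the function is a nonnegative combination of independent centered Bernoulli$(1/q)$ variables, whose third moment is nonpositive when $q\le2$. The corrections must therefore be small in total.

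Parts of this construction have precedents. Martingales along a cluster exploration go back to \citet{akn1987}, and transport arguments that reveal one coordinate at a time go back to \citet{fm1992}. The closest is the work of \citet{wuyang2026}, who prove a separation inequality for $1<q<2$ by deleting or contracting an edge at an active root and shifting the field at its other endpoint. We do not use their inequality.

\subsection{The action of the schedule}

Write $h(s)=-\log z(s)$ for the schedule \eqref{eq:schedule}.

\begin{proposition}\label{prop:action}
For every graph, all positive weights, and every $q\in(1,2]$,
\[
\int_0^1h'(s)^2\,Q\{h(s)\}\,ds\le17n.
\]
\end{proposition}

\noindent The proof, in Appendix~\ref{app:action}, integrates by parts to replace $b'$ and $b''$ by $b$, which has a bound that does not depend on the edges. The main theorem now follows.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
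Take $\nu_s=\mu_{z(s)}$ and $K_s=P_{z(s)}$. The function
\[
\sqrt{\nu_s(x)}=\sin^{|B|}(\pi s/2)\,\big[w_1(x)/Z\{z(s)\}\big]^{1/2}
\]
is smooth on $[0,1]$ and positive for $s>0$, and $P_z$ is continuous in $z$. The normalizing constants in $W$ telescope and $B_0=\varnothing$, so $W=\hat Z/Z$. Also,
\[
\sum_xf(x)\,\partial_s\nu_s(x)=-h'(s)\Cov_{\nu_s}(f,|B|).
\]
By Propositions~\ref{prop:cov} and~\ref{prop:action}, condition \eqref{eq:speed} holds with $\cA\le17n$. Proposition~\ref{prop:ais} gives \eqref{eq:main} and the total variation bound. Finally, $|W-1|>\eps$ implies $|\sqrt W-1|>(\sqrt2-1)\eps$. Markov's inequality yields
\begin{equation}\label{eq:tail}
\Pr\left(|\hat Z/Z-1|>\eps\right)\le\frac{53n}{T\eps^2},
\end{equation}
which is less than $1/4$ for $T=220n/\eps^2$. The expected number of sweeps is $T$.
\end{proof}

\subsection{Comparison with exact sampling}

The estimator \eqref{eq:estimator} learns the ratio $Z(1)/Z(0)$ only through the sets $B_i$. One might hope to need fewer of them if they were exact and independent. This is not so, in line with the lower bound of \citet{kolmogorov2018} for general Gibbs distributions.

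\begin{proposition}\label{prop:lower}
Let $1<q\le2$ and $0<\eps\le1/2$, and let $n\ge18/(q-1)$ be even. Consider a procedure that knows $n$ and $q$ and otherwise sees only $T$ exact draws of $B$ from distributions $\mu_z$, where each $z\in[0,1]$ may depend on the earlier draws. Suppose that, for every weighted graph on $n$ vertices, it estimates $Z(1)/Z(0)$ to relative error $\eps$ with probability at least $3/4$. Then
\[
T\ge\frac{(q-1)^2\,n}{365\,\eps^2}.
\]
\end{proposition}

\noindent The proof is in Appendix~\ref{app:lower}. For fixed $q$ and in the worst case over graphs, one sweep is thus worth a constant fraction of an exact sample.

\section{Discussion}\label{sec:discussion}

We have shown that a single annealing run of $O(n/\eps^2)$ cluster sweeps estimates the random-cluster partition function on every graph, at every temperature, for all $1\le q\le2$. The range of $q$ cannot be extended upward unless \#BIS has an FPRAS \citep{gj2012}. In the proof, the condition $q\ge1$ makes the corrections nonnegative, and the condition $q\le2$ makes the final third moment nonpositive.

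Several questions remain. Proposition~\ref{prop:lower} applies only to procedures that see the model through samples. Algorithms that use the graph more directly can be subquadratic under strong correlation decay \citep{anand2025}, and we do not know whether this is possible at all temperatures. Our results also do not bound the mixing time of the dynamics at a fixed field, and the sampler in Theorem~\ref{thm:main} is no faster than the counting algorithm. Finally, Proposition~\ref{prop:ais} asks for control of one statistic along one path, so it may be useful for other data augmentation algorithms whose spectral gaps are unknown.

\appendix
\numberwithin{equation}{section}

\section{Proof of Proposition~\ref{prop:ais}}\label{app:ais}

Let $\mathsf F$ be the joint law of the Poisson points and the path $(X_0,\dots,X_N)$. Define a backward law $\mathsf B$ with the same Poisson process by drawing $X_N\sim\nu_1$ and then $X_{i-1}\sim K_{s_i}(X_i,\cdot)$. By reversibility, the ratio of the backward to the forward probability of a path is $W$ whenever the forward probability is positive. Hence $\E(W)\le1$, and $a=\E(\sqrt W)$ is the Hellinger affinity of $\mathsf F$ and $\mathsf B$. It follows that
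\[
\E\{(\sqrt W-1)^2\}\le2(1-a),\qquad d_{\mathrm{TV}}(\mathsf F,\mathsf B)^2\le1-a^2\le2(1-a).
\]
Since $X_N\sim\nu_1$ under $\mathsf B$, both claims follow once we show that $1-a\le\cA/(4T)$.

We use the Euclidean inner product. Let $\psi_s=\sqrt{\nu_s}$, a unit vector, and for $s>0$ let
\[
D_s(x,y)=\psi_s(x)K_s(x,y)/\psi_s(y).
\]
The matrix $D_s$ is symmetric, has norm at most one, and fixes $\psi_s$. Summing over paths shows that
\[
\E\big(\sqrt W\mid s_1,\dots,s_N\big)=\langle\psi_1,\,D_{s_N}\cdots D_{s_1}\psi_0\rangle.
\]
Let $U(s)$ be the vector obtained by applying to $\psi_0$, in order, the matrices $D_{s_i}$ with $s_i\le s$. Then $U(s)=\psi_0-\sum_{i\ge1:\,s_i\le s,\,i\le N}(I-D_{s_i})U(s_i-)$. The vector $U(r-)$ is bounded and depends only on the points before $r$. The compensation formula for the Poisson process therefore shows that $u(s)=\E\{U(s)\}$ satisfies
\[
u(s)=\psi_0-T\int_0^s(I-D_r)u(r)\,dr.
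\]
We have $\langle\psi_0,u(0)\rangle=1$ and $\langle\psi_1,u(1)\rangle=a$.

For $s\in(0,1)$, put $f_s=u(s)/\psi_s$. Then
\[
\frac d{ds}\|u(s)\|^2=-2T\langle u(s),(I-D_s)u(s)\rangle=-2T\,\cE_s(f_s).
\]
Because $\|u(1)\|\ge a\ge0$, we obtain
\begin{equation}\label{eq:dissipation}
\int_0^1\cE_s(f_s)\,ds=\frac{1-\|u(1)\|^2}{2T}\le\frac{1-a^2}{2T}\le\frac{1-a}T.
\end{equation}
Next, $(I-D_s)\psi_s=0$ gives
\[
\frac d{ds}\langle\psi_s,u(s)\rangle=\langle\partial_s\psi_s,u(s)\rangle=\frac12\sum_xf_s(x)\,\partial_s\nu_s(x).
\]
We integrate this identity and apply \eqref{eq:speed}, the Cauchy--Schwarz inequality, and \eqref{eq:dissipation}:
\[
1-a\le\frac12\int_0^1\{\alpha(s)\,\cE_s(f_s)\}^{1/2}\,ds\le\frac12\left\{\frac{\cA(1-a)}T\right\}^{1/2}.
\]
Therefore $1-a\le\cA/(4T)$. \qed

\section{Proof of Proposition~\ref{prop:cov}}\label{app:cov}

\subsection{The augmented model}\label{app:rooted}

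Add to $G$ a root $\rho$, joined to every vertex by an edge of weight $h$. Such an edge has $p_e=1-z$. In this appendix, $\omega$ denotes a set of open edges of the enlarged graph. Let $R_v\in\{0,1\}$ indicate whether $v$ is active. We consider pairs $(\omega,R)$ in which $R$ is constant on clusters and $R_\rho=1$, with probability proportional to
\begin{equation}\label{eq:joint}
(q-1)^{\#\{\text{inactive clusters}\}}\prod_{e\in\omega}\left(e^{J_e}-1\right).
\end{equation}
The same formula defines a {\it rooted model} on any weighted multigraph with a root. Let $B=\{v:R_v=0\}$ and $X=(B,\omega\cap E(B))$. We need four properties.

\begin{itemize}
\item[(i)] Given $\omega$, the clusters not containing $\rho$ are independently active with probability $1/q$.
\item[(ii)] Given $X$, the edges are independent. An edge $e=uv$ with $R_u=1$ is open with probability $p_eR_v$, and the edges inside $B$ are determined by $X$.
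\item[(iii)] Let $e=\rho v$ with $v\ne\rho$. Conditioning on $e$ being closed gives the rooted model on the graph with $e$ deleted. Conditioning on $e$ being open gives the rooted model on the graph with $e$ contracted.
\item[(iv)] For all vertices $u$ and $v$, $\Cov(R_u,R_v)\ge0$.
\end{itemize}

Properties (i)--(iii) can be read off from \eqref{eq:joint}, because active clusters have weight one. For (iv), the marginal law of $\omega$ is a random-cluster distribution with $q\ge1$. Increasing functions of $\omega$ are therefore nonnegatively correlated, by the FKG inequality \citep[Chapter~3]{grimmett2006}. By (i), $\Cov(R_u,R_v\mid\omega)\ge0$. Moreover, $\E(R_u\mid\omega)$ equals $1$ if $u$ is connected to $\rho$ and $1/q$ otherwise, so it is increasing. The law of total covariance gives (iv).

Summing \eqref{eq:joint} over the edges between active vertices gives $e^{h(n-|B|)}w_1(X)$, so $X\sim\mu_z$. If open edges at $\rho$ are identified with marks, then steps~1 and~2 of the sweep draw $\omega$ given $X$, and step~3 draws $X$ given $\omega$. Hence $P_z$ is reversible with respect to $\mu_z$, and
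\begin{equation}\label{eq:dirichlet}
\cE(f)=\E\left[\Var\{f(X)\mid\omega\}\right].
\end{equation}

Let $H_0=b(h)-|B|=\sum_{v\in V}R_v+b(h)-n$. We will construct a random variable $F$ such that
\begin{equation}\label{eq:goal}
\E(F\mid X)=H_0,\qquad\E(F\mid\omega)=0,\qquad\E(F^2)\le Q(h).
\end{equation}
The first two properties give
\[
-\Cov(f,|B|)=\E\{f(X)F\}=\E\big([f(X)-\E\{f(X)\mid\omega\}]\,F\big).
\]
The covariance bound then follows from the Cauchy--Schwarz inequality and \eqref{eq:dirichlet}.

\subsection{The exploration}

Fix an ordering of the $M=m+n$ edges and let $C_0=\{\rho\}$. At step $t\ge1$, let $e_t$ be the first unrevealed edge with exactly one endpoint in $C_{t-1}$, and let $v_t$ be its other endpoint. Reveal whether $e_t$ is open. Set $C_t=C_{t-1}\cup\{v_t\}$ if it is, and $C_t=C_{t-1}$ otherwise. If no such edge exists, the step is idle. After $M$ steps, $C_M$ is the cluster of $\rho$.

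Let $\cF_t$ be the $\sigma$-field generated by the first $t$ steps, and let $\E_t$ denote conditional expectation given $\cF_t$. By (iii), the conditional law given $\cF_t$ is a rooted model in which $C_t$ has been merged into the root. Property (iv) therefore holds conditionally on $\cF_t$.

We construct $H_1,\dots,H_M$ so that, for every $t$,
\begin{equation}\label{eq:invariant}
H_t=\gamma_t+\sum_{v\notin C_t}\lambda_{t,v}R_v,\qquad\lambda_{t,v}\ge0,\qquad\E_t(H_t)=0,
\end{equation}
where $\gamma_t$ and $\lambda_{t,v}$ are $\cF_t$-measurable. This holds for $t=0$. At an idle step, set $H_t=H_{t-1}$. At any other step, write $v=v_t$ and $p=p_{e_t}\in(0,1)$, let $\xi$ be the indicator that $e_t$ is open, and define
\[
r=\E_{t-1}(R_v),\qquad c=\frac{\E_{t-1}(H_{t-1}R_v)}{r},\qquad\Delta_t=\frac{c}{1-p}\,(\xi-pR_v),\qquad H_t=H_{t-1}-\Delta_t.
\]
Here $r\ge1/q$ by (i). Since $H_{t-1}$ is conditionally centered with nonnegative coefficients, (iv) gives $c\ge0$.

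The edge $e_t$ is determined by $\cF_{t-1}$, has not been revealed, and has an active endpoint in $C_{t-1}$. By (ii),
\begin{equation}\label{eq:bernoulli}
\xi\mid X,\cF_{t-1}\ \sim\ \operatorname{Bernoulli}(pR_v).
\end{equation}
In particular,
\begin{equation}\label{eq:centered}
\E(\Delta_t\mid X,\cF_{t-1})=0.
\end{equation}

We now check \eqref{eq:invariant}. If $\xi=1$, then $R_v=1$ and $H_t=H_{t-1}-c$, which has the required form. By \eqref{eq:bernoulli}, the law of $X$ given $\cF_{t-1}$ and $\xi=1$ equals its law given $\cF_{t-1}$ and $R_v=1$. The mean of $H_{t-1}$ under this law is $c$, so $\E_t(H_t)=0$ on $\{\xi=1\}$. If $\xi=0$, then $H_t=H_{t-1}+cpR_v/(1-p)$, and the coefficients remain nonnegative. By \eqref{eq:centered}, $\E_{t-1}(H_t)=0$. The outcome $\xi=1$ contributes zero to this mean, so $\E_t(H_t)=0$ on $\{\xi=0\}$ as well.

Set $F=H_M$. Equation \eqref{eq:centered} gives $\E(F\mid X)=H_0$. Since $C_M$ is the cluster of $\rho$, property (i) gives
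\[
\E(F\mid\omega)=\gamma_M+\frac1q\sum_{v\notin C_M}\lambda_{M,v}.
\]
The right side is $\cF_M$-measurable, so it equals $\E_M(F)=0$. This proves the first two statements in \eqref{eq:goal}. It also shows that
\[
F=\sum_{C\not\ni\rho}\lambda(C)\,(R_C-1/q),\qquad\lambda(C)=\sum_{v\in C}\lambda_{M,v}\ge0,
\]
where the first sum is over clusters and $R_C$ is the common value of $R$ on $C$. Using (i) once more, together with $q\le2$,
\begin{equation}\label{eq:skew}
\E(F^3\mid\omega)=\frac1q\Big(1-\frac1q\Big)\Big(1-\frac2q\Big)\sum_{C\not\ni\rho}\lambda(C)^3\le0.
\end{equation}

\subsection{Second and third moments}

At a step that is not idle, define the $\cF_{t-1}$-measurable quantities
\[
o_t=pr=\Pr(\xi=1\mid\cF_{t-1}),\qquad d_t=\frac c{\sqrt{1-p}}\ge0.
\]
At an idle step, set $o_t=d_t=0$. Every revealed open edge adds a new vertex, so
\begin{equation}\label{eq:count}
\E\Big(\sum_{t=1}^Mo_t\Big)=\E(|C_M|-1)\le n.
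\end{equation}
By \eqref{eq:bernoulli},
\[
\E(\Delta_t^2\mid X,\cF_{t-1})=\frac{c^2p}{1-p}\,R_v,\qquad
\E(\Delta_t^3\mid X,\cF_{t-1})=\frac{c^3p(1-2p)}{(1-p)^2}\,R_v.
\]
The variable $H_{t-1}$ is determined by $X$ and $\cF_{t-1}$. When we expand $(H_{t-1}-\Delta_t)^2$ and $(H_{t-1}-\Delta_t)^3$, the terms linear in $\Delta_t$ therefore have mean zero, by \eqref{eq:centered}. Using $\E_{t-1}(H_{t-1}R_v)=cr$, we find
\begin{align}
\E_{t-1}(H_t^2-H_{t-1}^2)&=\frac{c^2pr}{1-p}=o_td_t^2,\label{eq:second}\\
\E_{t-1}(H_t^3-H_{t-1}^3)&=\frac{3c^3pr}{1-p}-\frac{c^3pr(1-2p)}{(1-p)^2}=\frac{2-p}{\sqrt{1-p}}\;o_td_t^3\ \ge\ 2\,o_td_t^3.\label{eq:third}
\end{align}
The last inequality holds because $1+(1-p)\ge2\sqrt{1-p}$.

By \eqref{eq:cumulants}, $\E(H_0^2)=-b'(h)$ and $\E(H_0^3)=-b''(h)$. Summing \eqref{eq:third} over $t$ and applying \eqref{eq:skew} gives
\begin{equation}\label{eq:cubic}
0\le2\,\E\Big(\sum_{t=1}^Mo_td_t^3\Big)\le\E(F^3)-\E(H_0^3)\le b''(h).
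\end{equation}
Finally, we sum \eqref{eq:second} and apply H\"older's inequality with \eqref{eq:count} and \eqref{eq:cubic}:
\[
\E(F^2)=-b'(h)+\E\Big(\sum_{t=1}^Mo_td_t^2\Big)\le-b'(h)+n^{1/3}\left\{\frac{b''(h)}2\right\}^{2/3}=Q(h).
\]
This completes the proof of \eqref{eq:goal}. \qed

\section{Proof of Proposition~\ref{prop:action}}\label{app:action}

In the expansion \eqref{eq:Zz}, given $\omega\subseteq E$, a cluster $C$ is inactive with odds $(q-1)z^{|C|}\le z$. Hence
\begin{equation}\label{eq:bbound}
0\le b(h)\le\frac n{1+e^h}.
\end{equation}
Moreover, $b=zZ'(z)/Z(z)$ is a smooth function of $z\in[0,1]$ that vanishes at $z=0$. For a fixed graph, both $b$ and $b'$ are thus $O(e^{-h})$ as $h\to\infty$. This makes all boundary terms at infinity below vanish.

Let $y(h)=\sqrt{e^h-1}$. The schedule satisfies $|h'(s)|=\pi\cot(\pi s/2)=\pi\,y\{h(s)\}$, so
\[
\int_0^1h'(s)^2Q\{h(s)\}\,ds=\pi\int_0^\infty(-b')\,y\,dh+\pi\left(\frac n4\right)^{1/3}\int_0^\infty(b'')^{2/3}\,y\,dh.
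\]
For the first integral, integration by parts and \eqref{eq:bbound} give
\[
\int_0^\infty(-b')\,y\,dh=\int_0^\infty b\,y'\,dh\le n\int_0^\infty\frac{dy}{2+y^2}=\frac{\pi n}{2\sqrt2}\le1.12\,n.
\]

For the second integral, let $g(h)=(e^h-1)e^{-h/8}$. Then $g(0)=0$, $g'(0)=1$, and $g''(h)\le(49/64)e^{7h/8}$. Integrating by parts twice and using \eqref{eq:bbound},
\[
\int_0^\infty b''g\,dh=b(0)+\int_0^\infty b\,g''\,dh\le\frac n2+\frac{49n}{64}\int_0^\infty e^{-h/8}\,dh\le7n.
\]
Since $1\le z^{3/4}+(1-z)^{1/2}$ on $[0,1]$, we also have
\[
\int_0^\infty\frac{y^3}{g^2}\,dh=\int_0^1z^{-3/4}(1-z)^{-1/2}\,dz\le\int_0^1\left\{(1-z)^{-1/2}+z^{-3/4}\right\}dz=6.
\]
Because $b''\ge0$, H\"older's inequality gives
\[
\int_0^\infty(b'')^{2/3}\,y\,dh\le\Big(\int_0^\infty b''g\,dh\Big)^{2/3}\Big(\int_0^\infty\frac{y^3}{g^2}\,dh\Big)^{1/3}\le(7n)^{2/3}\,6^{1/3}.
\]
The total is at most $\pi(1.12+73.5^{1/3})\,n\le\pi(1.12+4.19)\,n<17n$. \qed

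\section{Proof of Theorem~\ref{thm:dense}}\label{app:dense}

{\it Accuracy.} Let $Z_S$ be $e^{J(S)}$ times the partition function of $G/S$. Summing over $\omega\cap S$ shows that
\[
Z_S=\sum_{\omega\subseteq E}q^{k(\omega\cup S)}\prod_{e\in\omega}\left(e^{J_e}-1\right).
\]
Each term is at most the corresponding term of \eqref{eq:Z}. The two are equal if $\omega$ connects the endpoints of every edge of $S$. Let $\phi_e$ be the probability, under the random-cluster distribution on $G$, that the endpoints of $e$ are not connected. Then
\[
0\le1-Z_S/Z\le\sum_{e\in S}\phi_e.
\]

Let $\theta_e$ be the probability that the endpoints of $e$ are connected in percolation at intensity $1/(2L)$, so that $\Pr(e\in S)=\theta_e^L$. Under the random-cluster distribution, an edge $e$ is closed with conditional probability at most
\[
\frac q{e^{J_e}-1+q}\le\frac2{e^{J_e}+1}\le e^{-J_e/2},
\]
whatever the states of the other edges. Revealing the edges one at a time, we can therefore couple a random-cluster configuration so that it contains a percolation at intensity $1/2$. The latter is the union of $L$ independent percolations at intensity $1/(2L)$, so $\phi_e\le(1-\theta_e)^L$. Hence
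\[
\E(1-Z_S/Z)\le\sum_{e\in E}\{\theta_e(1-\theta_e)\}^L\le m4^{-L}\le\eps/100.
\]
By Markov's inequality, $(1-\eps/2)Z\le Z_S\le Z$ except with probability $0.02$. Given $S$, inequality \eqref{eq:tail} shows that the output has relative error at most $\eps/2$ for $Z_S$, except with probability $0.212$. When both events occur, the relative error for $Z$ is at most $\eps$.

{\it Running time.} Finding $S$ and forming $G/S$ takes $O\{(m+n)L\}$ time. We bound the remaining weight with a continuous form of the sampling lemma of \citet{kkt1995}. Couple the percolations at all intensities by opening each edge $e$ at an independent exponential time of rate $J_e$. Let $\Lambda(t)$ be the expected total weight of the edges that join distinct clusters at time $t$. The function $\Lambda$ is nonincreasing, and it is the rate at which the expected number of clusters falls. Thus $t\Lambda(t)\le\int_0^t\Lambda\le n$. Every edge outside $S$ joins distinct clusters in at least one of the $L$ percolations, so
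\[
\E\{J(E\setminus S)\}\le L\,\Lambda\{1/(2L)\}\le2nL^2.
\]

A sweep on $G/S$ can be run in expected time $O\{n+J(E\setminus S)\}$. In place of $\eta$, store only the partition of $B$ into clusters, which is all that later sweeps use. For step~1, draw a Poisson number of edges with mean $J(E\setminus S)$, independently and with probabilities proportional to $J_e$. Each draw takes constant time with an alias table built once. Each edge $e$ is then drawn at least once with probability $p_e$, independently of the others. Keep the drawn edges whose endpoints are both active, and find the clusters by a graph search. The total expected time is $O\{(m+n)L+TnL^2\}$, and $L=O\{\log(n/\eps)\}$ because $m\le n^2$. \qed

\section{Proof of Proposition~\ref{prop:lower}}\label{app:lower}

Let $\beta=q-1$. Take $n/2$ disjoint edges with a common weight $J$, where $\theta=e^{-J}\in[1/4,1/2]$. Under $\mu_z$, the intersections of $B$ with these edges are independent. The four possible intersections with one edge have weights proportional to
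\[
1,\qquad\beta\theta z,\qquad\beta\theta z,\qquad\beta\{1-(1-\beta)\theta\}z^2.
\]
Summing them gives $Z(1)/Z(0)=\{q(1+\beta\theta)\}^{n/2}$.

Compare $\theta=1/4$ with $\theta=1/4+\delta$, where $\delta=9\eps/(\beta n)\le1/4$. The logarithms of the two ratios differ by at least
\[
\frac n2\cdot\frac{2\beta}3\,\delta=3\eps>\log\frac{1+\eps}{1-\eps}.
\]
The procedure therefore distinguishes the two graphs with error probabilities at most $1/4$. Its two transcripts are at total variation distance at least $1/2$, so their Kullback--Leibler divergence is at least $1/2$ by Pinsker's inequality.

A draw at $z=0$ carries no information. For $z>0$, the logarithm of each of the four weights has derivative in $[-2,4]$ with respect to $\theta$. The log likelihood ratio for one edge thus varies over an interval of length at most $6\delta$. By Hoeffding's lemma, the divergence for one edge is at most $(6\delta)^2/8$. The chain rule, which allows the values of $z$ to be chosen adaptively, gives
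\[
\frac12\le T\cdot\frac n2\cdot\frac{(6\delta)^2}8=\frac{729\,T\eps^2}{4\beta^2n}.
\]
Hence $T\ge\beta^2n/(365\,\eps^2)$. \qed

\end{document}
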